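\documentclass[11pt]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem*{thmA}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\Sn}{\mathbb{S}^n}
\newcommand{\R}{\mathbb{R}}
\newcommand{\rr}{\mathfrak{r}}
\newcommand{\nb}{\bar{\nabla}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cW}{\mathcal{W}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diam}{diam}
\numberwithin{equation}{section}

\begin{document}

\title[Small powers of the Gauss curvature]{Generic degeneration in the flow by small powers of the Gauss curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study closed convex hypersurfaces of $\R^{n+1}$ moving by the $\alpha$-th power of their Gauss curvature, for $0<\alpha<\frac1{n+2}$. Using the polar body and the action of the special linear group, we prove that every solution either converges to a soliton after rescaling or becomes infinitely eccentric at a power rate. The second behavior is generic: the initial data of the first kind form a closed set of codimension exactly $n(n+3)/2$.
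\end{abstract}

\maketitle

\section{Introduction}
Let $n\geq2$, and let $\cC$ be the set of convex bodies in $\R^{n+1}$ with smooth boundary and positive Gauss curvature. We identify $K\in\cC$ with its support function $s:\Sn\to\R$, so that $\cC$ is an open subset of $C^\infty(\Sn)$. Write $\bar g$, $\nb$ and $dz$ for the metric, connection and measure of $\Sn$. The boundary point with outer normal $z$ is $x(z)=sz+\nb s$. The principal radii at this point are the eigenvalues of
$$\rr_{ij}=\nb_i\nb_js+s\bar g_{ij},$$
whose inverse we denote by $\rr^{ij}$. The Gauss curvature is $\cK=1/S_n$ with $S_n=\det_{\bar g}\rr$, and the mean curvature is $\cH=\rr^{ij}\bar g_{ij}$. We write $V(K)$ for the volume, $r_-(K)$ and $r_+(K)$ for the inner and outer radii, and $\rho(K)=r_+(K)/r_-(K)$ for the eccentricity.

For $\alpha>0$, consider the bodies $K_t$, with $K_0=K\in\cC$, whose support functions solve
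\begin{equation}\label{e: flow}
\partial_ts=-F,\qquad F=\cK^\alpha=S_n^{-\alpha}.
\end{equation}
Firey \cite{F} introduced the case $\alpha=1$. By Tso \cite{Tso} and Chow \cite{C}, the solution exists on a maximal finite interval $[0,T)$ and shrinks to a point $o$. The ball that vanishes at time $T$ has radius
$$\sigma(t)=\big((1+n\alpha)(T-t)\big)^{\frac1{1+n\alpha}},$$
so the comparison principle gives $r_-(K_t)\leq\sigma(t)\leq r_+(K_t)$. A \emph{soliton} is a body in $\cC$ with $\cK^\alpha=s$. Such a body shrinks homothetically.

The shape of $K_t$ near time $T$ is known when $\alpha\geq\frac1{n+2}$. For $\alpha=\frac1{n+2}$ it becomes ellipsoidal \cite{A96}. For $\alpha>\frac1{n+2}$ it becomes round, by work of Chow \cite{C}, Andrews \cite{A99,A00}, Guan and Ni \cite{GN}, Andrews, Guan and Ni \cite{AGN}, and Brendle, Choi and Daskalopoulos \cite{BCD}. Round point theorems have since been obtained in space forms, for the same powers \cite{CH}, and for the $\sigma_k$-flows \cite{LWZZ}.

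For smaller powers, the closest results concern curves. Andrews proved that for $n=1$ and $\alpha<\frac13$ the isoperimetric ratio generically tends to infinity \cite{A02}, and he classified the planar solitons \cite{A03}. For $n\geq2$, non-spherical solitons exist when $\alpha$ is small \cite{A00}. The soliton equation is then an $L_p$ Minkowski problem with supercritical exponent $p=1-1/\alpha<-n-1$, see \cite{CW,GLW}. To our knowledge no classification of its solutions is available, and the behavior of a generic solution of \eqref{e: flow} has remained open. We settle the latter question for all of the remaining powers, without classifying the solitons and without any symmetry assumption.

\begin{thmA}[Main Theorem]
Let $0<\alpha<\frac1{n+2}$ and $N=\frac{n(n+3)}2$. There are constants $\Lambda,\gamma>0$, depending only on $n$ and $\alpha$, and a partition $\cC=\cA\cup\cD$ with the following properties.
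\begin{enumerate}
\item[(a)] If $K\in\cA$, then $\rho(K_t)\leq\Lambda$ on $[0,T)$, and $(K_t-o)/\sigma(t)$ converges in $C^\infty$ to a soliton as $t\to T$. If $K\in\cD$, then, for some $C=C(K,\alpha)$,
$$C^{-1}\sigma(t)^2\leq r_-(K_t)\leq C\sigma(t)^{1+\gamma},\qquad r_+(K_t)\geq C^{-1}\sigma(t)^{1-\gamma}.$$
\item[(b)] The set $\cD$ is open in $\cC$ for the Hausdorff metric and dense for the $C^\infty$ topology. More generally, let $Y$ be a closed ball in $\R^k$ with $0\leq k<N$. Then the smooth families $Y\to\cC$ with values in $\cD$ are open and dense among all smooth families.
\item[(c)] For every $K\in\cC$ there is a symmetric positive definite $g\in SL(n+1)$ with $gK\in\cA$. The density of families in {\rm(b)} fails for $k=N$.
\end{enumerate}
\end{thmA}

Since the largest principal curvature of a body is at least $1/r_-$, the generic singularity is of type II. We do not determine the best $\gamma$ or the profile of the degenerating solutions.

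The method comes from Ivaki and Stancu \cite{IS}, who bound the speed of a centro-affine flow from below by passing to the polar body, and who control the shape modulo $SL(n+1)$. Section \ref{s: curv} adapts their estimate. The flow \eqref{e: flow} is not $SL(n+1)$ invariant, but its entropy is a moment of the polar body, of order $\frac1\alpha-n-2$, and linear maps act on this moment explicitly. The first variation of that action forces eccentric bodies to become more eccentric, and the second variation makes every soliton unstable. Both arguments need the order to be positive, which is exactly our restriction on $\alpha$.

Several other ideas are borrowed. The entropy is that of \cite{F,A97,GN,AGN}. Convergence under an eccentricity bound is essentially due to Andrews \cite{A97,A00}, following Simon \cite{Si}. Linear variations give the obstruction of Chou and Wang \cite{CW} and, for symmetric bodies, Milman's eigenvalue bound \cite{M}. Perturbing initial data by means of backward uniqueness is a known device, used for mean curvature flow in \cite{SX}. The degree argument for (c) is in the spirit of Guang, Li and Wang \cite{GLW}.

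From now on $0<\alpha<\frac1{n+2}$, and
$$q=\frac1\alpha-1,\qquad m=q-(n+1)>0.$$

\section{Two-sided bounds on the principal curvatures}\label{s: curv}
The bounds of this section do not depend on the initial curvature. Estimates of this kind were first obtained in \cite{A00}. We derive them by the polar method of \cite{IS}, which was applied to the Gauss curvature flow in \cite{I}.

Throughout the section, $s$ solves \eqref{e: flow} on $[0,t_0]$ with $0<R_-\leq s\leq R_+$, and $c,C>0$ depend only on $n,\alpha,R_\pm$. Differential inequalities for maxima and minima hold for almost every time.

\begin{lemma}[Upper bound on the speed]\label{l: upper}
We have $F\leq C\big(1+t^{-\frac{n\alpha}{1+n\alpha}}\big)$.
\end{lemma}
\begin{proof}
Following \cite{Tso}, put $\Psi=F/(s-R_-/2)$. At a spatial maximum of $\Psi$ we have $\nb^2F+F\bar g\leq\Psi(\rr-\frac{R_-}2\bar g)$. Since $\partial_tF=\alpha F\rr^{ij}(\nb_i\nb_jF+F\bar g_{ij})$ and $\cH\geq nF^{\frac1{n\alpha}}$, at this point
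$$\partial_t\Psi\leq\Psi^2\Big(1+n\alpha-\frac{\alpha R_-}2\cH\Big)\leq\Psi^2\big(C-c\Psi^{\frac1{n\alpha}}\big).$$
Integration gives the claim.
\end{proof}

Let $K^\circ=\{y:\langle x,y\rangle\leq1\text{ for all }x\in K\}$ be the polar body. We mark its geometric quantities with a circle.

\begin{lemma}[Lower bound on the speed]\label{l: lower}
We have $F\geq c\,t^{\frac{n\alpha}{1-n\alpha}}$.
\end{lemma}
\begin{proof}
Associate to $x(z)\in\partial K_t$ the point $x^\circ=z/s(z)\in\partial K_t^\circ$. At associated points,
$$s=1/|x^\circ|,\qquad \frac{\partial_ts^\circ}{s^\circ}=-\frac{\partial_ts}s,\qquad \frac{\cK}{s^{n+2}}=(s^\circ)^{n+2}S_n^\circ;$$
see \cite{H} for the last identity. As $1-(n+2)\alpha=m\alpha$, the polar bodies expand with speed
$$G:=\partial_ts^\circ=(s^\circ)^{1+(n+2)\alpha}\,|x^\circ|^{m\alpha}\,(S_n^\circ)^\alpha,\qquad |x^\circ|^2=(s^\circ)^2+|\nb s^\circ|^2.$$
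Both $s^\circ$ and $|x^\circ|$ lie between $1/R_+$ and $R:=1/R_-$. At a spatial minimum of $\Phi=G/(2R-s^\circ)$ we have
$$\nb G=-\Phi\nb s^\circ,\qquad \nb^2G+G\bar g\geq\Phi(2R\bar g-\rr^\circ).$$
There $\partial_t\log s^\circ>0$, $\partial_t\log|x^\circ|\geq-\Phi$ and $\partial_t\log S_n^\circ\geq\Phi(2R\cH^\circ-n)$. Hence
$$\partial_t\Phi\geq\Phi^2(1-m\alpha-n\alpha+2\alpha R\cH^\circ)=2\alpha\Phi^2(1+R\cH^\circ)\geq c\,\Phi^{2-\frac1{n\alpha}},$$
where we used $\cH^\circ\geq n(S_n^\circ)^{-1/n}$. Since $n\alpha<1$, it follows that $\Phi^{\frac1{n\alpha}-1}\geq ct$. Finally, $F=sG/s^\circ$ at associated points.
\end{proof}

\begin{lemma}[Bounds on the principal curvatures]\label{l: curv}
The maximum $r(t)$ of the principal radii of $K_t$ is non-increasing. For $0<t_1<t_0$, the principal curvatures, their reciprocals and all derivatives of $s$ are bounded on $[t_1,t_0]$ in terms of $n,\alpha,R_\pm,t_1$ and the order of differentiation.
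\end{lemma}
\begin{proof}
Work at a point where $r(t)$ is attained, in a frame in which $\rr$ is diagonal and $\rr_{11}=r(t)$. The function $-S_n^{-\alpha}$ is concave in $\rr$, and $\nb_1\nb_1\rr_{kk}=\nb_k\nb_k\rr_{11}+\rr_{kk}-\rr_{11}$. Therefore
$$\partial_t\rr_{11}=-\nb_1\nb_1F-F\leq\alpha F\sum_k\rr^{kk}\nb_1\nb_1\rr_{kk}-F\leq F(n\alpha-1-\alpha\cH r)\leq-\alpha F\cH r.$$
This proves the first assertion.

At the same point $\cH\geq(\cK r)^{\frac1{n-1}}$. By Lemma \ref{l: lower}, $r'\leq-c_1r^{\frac n{n-1}}$ for $t\geq t_1/4$, with $c_1$ depending also on $t_1$. So $r$ is bounded for $t\geq t_1/2$, and Lemma \ref{l: upper} then bounds the radii from below. Thus \eqref{e: flow} is concave and uniformly parabolic for $t\geq t_1/2$. Krylov's theorem \cite{K} and the Schauder estimates give the remaining bounds.
\end{proof}

\section{Growth of the polar moment}\label{s: moment}
Unless stated otherwise, constants in this section depend only on $n$ and $\alpha$, and $a\asymp b$ means $ca\leq b\leq Ca$. For $x$ in the interior of $K$, put
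$$I(K,x)=\int_{\Sn}(s-\langle x,z\rangle)^{-q}dz=q\int_{(K-x)^\circ}|y|^m\,dy.$$
This function of $x$ has positive definite Hessian, and it tends to infinity at $\partial K$ because $q>n$. It therefore has a unique minimum point $e(K)$, which varies smoothly along the flow. Define
$$I(K)=I(K,e(K)),\qquad J(K)=V(K)^{\frac q{n+1}}I(K).$$
The functional $J$ is continuous and invariant under similarities. If $0$ is interior to $K$ and $A$ is a symmetric matrix, then $(e^AK)^\circ=e^{-A}K^\circ$, and so
\begin{equation}\label{e: action}
I(e^AK,0)=e^{-\tr A}\int_{\Sn}|e^{-A}z|^m\,s^{-q}\,dz.
\end{equation}

\begin{lemma}[Position of the center]\label{l: center}
If $e(K)=0$, there is an ellipsoid $E$ centered at the origin with $E\subset K\subset CE$. For every $K\in\cC$,
\begin{equation}\label{e: J}
I(K)\asymp V(K)^{-1}r_-(K)^{-m},\qquad c\rho(K)^{\frac m{n+1}}\leq J(K)\leq C\rho(K)^{\frac{mn}{n+1}}.
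\end{equation}
\end{lemma}
\begin{proof}
Every convex body $M$ satisfies
\begin{equation}\label{e: mass}
\int_M|y|^mdy\geq cV(M)(\diam M)^m.
\end{equation}
Indeed, if $y_1\in M$ has maximal norm, then $|y|\geq\frac14\diam M$ on the subset $\frac34y_1+\frac14M$ of $M$.

Let $L=K^\circ$. The condition $e(K)=0$ gives $\int z\,s^{-q-1}dz=0$, that is, $\int_Ly|y|^mdy=0$. Fix a unit vector $v$, and let $[-a',a]$ be the range of $\langle y,v\rangle$ on $L$. Suppose that $a'\leq a$, and choose $y_0\in L$ with $\langle y_0,v\rangle=a$. On $M=\frac34y_0+\frac14L\subset L$ we have $\langle y,v\rangle\geq a/2$. By \eqref{e: mass},
$$caV(L)(\diam L)^m\leq\int_L\langle y,v\rangle_+|y|^mdy=\int_L\langle y,v\rangle_-|y|^mdy\leq a'V(L)(\diam L)^m.$$
Hence $a\leq Ca'$. Thus $-L\subset CL$, and $K\subset C(K\cap-K)$. John's lemma applied to $K\cap-K$ provides $E$.

Let $a_1\geq\dots\geq a_{n+1}$ be the semi-axes of $E$. Then $r_+(K)\asymp a_1$, $r_-(K)\asymp a_{n+1}$, $V(L)\asymp V(K)^{-1}$ and $\diam L\asymp a_{n+1}^{-1}$. Now \eqref{e: mass} gives the estimate for $I$. The estimate for $J$ follows, since $c\rho\leq V/r_-^{n+1}\leq C\rho^n$.
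\end{proof}

With the origin at $e(K)$, consider the probability measures
$$d\mu=\frac{sS_n\,dz}{(n+1)V(K)},\qquad d\nu=\frac{s^{-q}dz}{I(K)},$$
and write $d\nu=\varphi\,d\mu$. The next lemma is the main step of this section.

\begin{lemma}[Separation of the two measures]\label{l: sep}
There are $\rho_0,c>0$ such that $\int|\varphi-1|\,d\mu\geq c$ whenever $\rho(K)\geq\rho_0$.
\end{lemma}
\begin{proof}
Take the first coordinate axis along the longest axis of $E$, and put
$$\chi(z)=\frac{x_1(z)\,z_1}{s(z)}.$$
Since $x(z)\in CE$ and $z/s(z)\in E^\circ$, we have $|\chi|\leq C$. The divergence theorem on $K$ gives $\int\chi\,d\mu=\frac1{n+1}$.

Let $A$ be the orthogonal projection onto the first axis. The derivative at $\varepsilon=0$ of the support function of $e^{\varepsilon A}K$ is $x_1z_1$. Differentiating \eqref{e: action} along $\varepsilon A$, we obtain $q\int\chi\,d\nu=1+m\int z_1^2\,d\nu$. Therefore
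\begin{equation}\label{e: KW}
\int\chi\,(1-\varphi)\,d\mu=\frac mq\Big(\frac1{n+1}-\int z_1^2\,d\nu\Big).
\end{equation}
Let $\theta=\min\{2,m\}$. On $K^\circ\subset E^\circ$ we have
$$y_1^2|y|^{m-2}\leq|y_1|^\theta|y|^{m-\theta}\leq a_1^{-\theta}a_{n+1}^{\theta-m}.$$
With \eqref{e: mass}, this yields
$$\int z_1^2\,d\nu=\frac{\int_{K^\circ}y_1^2|y|^{m-2}dy}{\int_{K^\circ}|y|^mdy}\leq C\rho(K)^{-\theta}.$$
For large $\rho(K)$, the right side of \eqref{e: KW} is thus at least $\frac m{2q(n+1)}$. The claim follows because $|\chi|\leq C$.
\end{proof}

\begin{lemma}[Growth of $J$]\label{l: growth}
The function $J(K_t)$ is non-decreasing. There are $J_0,\gamma_0>0$ such that
$$\frac d{dt}\log J(K_t)\geq-\gamma_0\frac d{dt}\log V(K_t)\qquad\text{whenever }J(K_t)>J_0.$$
\end{lemma}
\begin{proof}
At a given time, place the origin at $e(K_t)$. Since this point is a minimum, its motion does not contribute to the derivative of $I$. The definitions give
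$$\frac Fs=h\varphi^\alpha,\qquad\text{where } h=\Big(\frac{I}{(n+1)V}\Big)^\alpha.$$
By Jensen's inequality,
\begin{equation}\label{e: IV}
\begin{aligned}
\frac d{dt}\log I&=qh\int\varphi^{1+\alpha}d\mu\geq qh,\\
-\frac d{dt}\log V&=(n+1)h\int\varphi^\alpha d\mu\leq(n+1)h.
\end{aligned}
\end{equation}
We have $\int\varphi\,d\mu=1$, and $1-\varphi^\alpha\geq\alpha(1-\varphi)$ by concavity. Hence
$$\frac d{dt}\log J=qh\int(\varphi^\alpha-1)(\varphi-1)\,d\mu\geq\alpha qh\int(1-\varphi)_+^2\,d\mu\geq\frac{\alpha qh}4\Big(\int|\varphi-1|\,d\mu\Big)^2.$$
By \eqref{e: J}, we may choose $J_0$ so that $J>J_0$ implies $\rho\geq\rho_0$. Lemma \ref{l: sep} and the second line of \eqref{e: IV} complete the proof.
\end{proof}

\begin{lemma}[Remaining time]\label{l: time}
We have $T-t\asymp\big(V(K_t)^2r_-(K_t)^m\big)^\alpha$. Consequently, with $\eta=\frac{2\alpha}{1+n\alpha}$,
$$c\,r_-(K_t)\rho(K_t)^{\eta}\leq\sigma(t)\leq C\,r_+(K_t)\rho(K_t)^{-\eta}.$$
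\end{lemma}
\begin{proof}
We may assume that $t=0$ and $e(K_0)=0$. By \eqref{e: IV}, $\frac d{dt}I(K_t)^{-\alpha}\leq-cV(K_0)^{-\alpha}$. Hence $T\leq C(V(K_0)/I(K_0))^\alpha$, and \eqref{e: J} gives the upper bound.

For the lower bound, let $E\subset K_0$ be as in Lemma \ref{l: center}, and let $P=a_1\cdots a_{n+1}$. For this ellipsoid,
$$S_n^{-\alpha}=P^{-2\alpha}s_E^{1-m\alpha}\leq(P^2a_{n+1}^m)^{-\alpha}s_E.$$
Let $\ell(0)=1$ and $\ell'=-(P^2a_{n+1}^m)^{-\alpha}\ell^{-n\alpha}$. Then $\ell(t)s_E$ is a subsolution of \eqref{e: flow}, so $\ell(t)E\subset K_t$. This gives $(1+n\alpha)T\geq(P^2a_{n+1}^m)^\alpha$.

The last assertion follows from $c\rho r_-^{n+1}\leq V\leq Cr_+^{n+1}/\rho$ and $\alpha(2n+2+m)=1+n\alpha$.
\end{proof}

Define $\cD$ to be the set of $K\in\cC$ such that $J(K_t)>J_0$ for some $t$, and put $\cA=\cC\setminus\cD$.

\begin{theorem}\label{t: dich}
There are $\Lambda,\gamma>0$ with the following properties. If $K\in\cA$, then $\rho(K_t)\leq\Lambda$ for all $t$. If $K\in\cD$, then $J(K_t)\to\infty$, and the bounds on $r_\pm(K_t)$ in part {\rm(a)} of the main theorem hold. The set $\cD$ is open in $\cC$ for the Hausdorff metric.
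\end{theorem}
\begin{proof}
The first assertion follows from \eqref{e: J}.

Let $K\in\cD$, and allow $c,C$ to depend on $K$. Lemma \ref{l: growth} gives $J(K_t)\geq cV(K_t)^{-\gamma_0}\to\infty$. Since $V\leq C\rho^nr_-^{n+1}\leq C\rho^n\sigma^{n+1}$, we deduce from \eqref{e: J} that
$$\rho(K_t)^{\frac{mn}{n+1}+n\gamma_0}\geq c\,\sigma(t)^{-(n+1)\gamma_0}.$$
Lemma \ref{l: time} now gives $r_-\leq C\sigma^{1+\gamma}$ and $r_+\geq c\sigma^{1-\gamma}$, with $\gamma=\gamma(n,\alpha)$.

By Lemma \ref{l: curv}, the principal radii never exceed $r(0)$. By Blaschke's rolling theorem, $K_t$ is then an intersection of balls of radius $r(0)$. It therefore contains the ball of radius $(\diam K_t)^2/(8r(0))$ about the midpoint of a diameter. Thus $r_-\geq c\sigma^2$.

Finally, choose $t$ with $\rho(K_t)>\Lambda$, and take the origin in the interior of $K$. If $(1-\varepsilon)K\subset K'\subset(1+\varepsilon)K$, then $K'_t$ lies between the bodies $(1\pm\varepsilon)K_{(1\pm\varepsilon)^{-1-n\alpha}t}$. For small $\varepsilon$ we get $\rho(K'_t)>\Lambda$, and so $K'\in\cD$.
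\end{proof}

\section{Convergence and instability of the rescaled flow}
For $K\in\cC$, put
$$\tau=\log\frac{\sigma(0)}{\sigma(t)},\qquad u_K(z,\tau)=\frac{s(z,t)-\langle o,z\rangle}{\sigma(t)}.$$
Then $u=u_K$ solves, for all $\tau\geq0$,
\begin{equation}\label{e: resc}
\partial_\tau u=u-S_n(u)^{-\alpha}.
\end{equation}

We recall some standard facts. If $t_1<T(K)$, then the solution of \eqref{e: flow} exists on $[0,t_1]$ for initial data near $K$, and it depends smoothly on those data. Since $K_{t_1}$ is arbitrarily small for $t_1$ near $T$, comparison with balls shows that $T$ and $o$ are continuous on $\cC$. Hence $u_K(\cdot,\tau)$ is continuous in $(K,\tau)$.

The derivative $\mathcal L_{K,t_1}$ of the time-$t_1$ map is the solution operator of
$$\partial_tv=\alpha F\rr^{ij}(\nb_i\nb_jv+v\bar g_{ij}).$$
Its range is dense in $L^2(\Sn)$. Indeed, suppose that $\psi$ is orthogonal to the range. The solution of the adjoint equation with value $\psi$ at time $t_1$ then vanishes at time $0$, so $\psi=0$ by backward uniqueness \cite{LM}.

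We will also use the following form of Simon's inequality.

\begin{thmA}[{\L}ojasiewicz--Simon inequality \cite{Si,FM}]
Let $\cF$ be a $C^2$ function near $\bar u\in H^{l+2}(\Sn)$ whose $L^2$ gradient $\cM$ is a real analytic map into $H^l(\Sn)$. Suppose that $\cM(\bar u)=0$ and that $\cM'(\bar u)$ is Fredholm of index zero. Then there are $c>0$ and $\theta\in[\frac12,1)$ such that $\|\cM(u)\|_{H^l}\geq c|\cF(u)-\cF(\bar u)|^\theta$ for $u$ near $\bar u$ in $H^{l+2}$.
\end{thmA}

We apply it with $l>n/2$ to
$$\cF(u)=V(u)+\frac1q\int_{\Sn}u^{-q}dz,\qquad \cM(u)=S_n(u)-u^{-1/\alpha},$$
where $V(u)=\frac1{n+1}\int uS_n(u)\,dz$. The zeros of $\cM$ in $\cC$ are the solitons. Near a soliton $\bar u$, the map $\cM$ is analytic because $H^l$ is a Banach algebra. Moreover, $\cM'(\bar u)=\frac{S_n(\bar u)}{\alpha\bar u}L$, where
$$Lw=\alpha\bar u\,\rr^{ij}(\nb_i\nb_jw+w\bar g_{ij})+w$$
is the linearization of \eqref{e: resc} at $\bar u$. The operator $L$ is elliptic and self-adjoint in $L^2(S_n(\bar u)\bar u^{-1}dz)$, so the Fredholm hypothesis holds.

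\begin{lemma}[Convergence]\label{l: conv}
If $K\in\cA$, then $u_K(\cdot,\tau)$ converges in $C^\infty$ to a soliton.
\end{lemma}
\begin{proof}
Fix $t$, and restart the flow from $K_t/\sigma(t)$ with the origin at the center of a largest inscribed ball. By Theorem \ref{t: dich}, the initial support function lies between $1/\Lambda$ and $2\Lambda$. By comparison with a ball, the solution stays between $1/(2\Lambda)$ and $2\Lambda$ for a time $\delta=\delta(n,\alpha)$.

Lemma \ref{l: curv} gives uniform bounds at time $\delta$. By Lemma \ref{l: lower}, the support function has decreased by at least $c>0$ in every direction by that time. The final point therefore lies at distance at least $c$ from the initial boundary. Since $t$ is arbitrary, $u=u_K$ and its principal radii lie between positive constants, and all derivatives of $u$ are bounded, uniformly in $\tau$.

It follows that $\partial_\tau u=\Theta\cM(u)$, with $\Theta$ between positive constants. Hence
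$$\frac d{d\tau}\cF(u)\geq c\|\cM(u)\|_{L^2}^2,\qquad \frac d{d\tau}\cF(u)\geq c\|\cM(u)\|_{L^2}\|\partial_\tau u\|_{L^2}.$$
As $\cF(u)$ is bounded, $u(\cdot,\tau_i)$ converges smoothly to a soliton $\bar u$ for some $\tau_i\to\infty$, and $\cF(u)$ increases to $\cF(\bar u)$.

By interpolation with the higher derivative bounds, the {\L}ojasiewicz--Simon inequality holds along the flow with the $L^2$ norm of $\cM(u)$ and some exponent $\theta'<1$. As long as $u$ is near $\bar u$, we thus have
$$c\|\partial_\tau u\|_{L^2}\leq-\frac d{d\tau}\big(\cF(\bar u)-\cF(u)\big)^{1-\theta'}.$$
The $L^2$ length of the trajectory after time $\tau_i$, up to its exit from the neighborhood of $\bar u$, therefore tends to zero as $i\to\infty$. By interpolation again, for large $i$ the trajectory never exits, and $u\to\bar u$ in $C^\infty$.
\end{proof}

\begin{lemma}[Instability of solitons]\label{l: index}
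At every soliton $\bar u$, the operator $L$ has at least $N+n+2$ positive eigenvalues, counted with multiplicity.
\end{lemma}
\begin{proof}
Let $\bar K$ be the body with support function $\bar u$. Take a symmetric matrix $A$ and a vector $b$, not both zero, and let $u_\varepsilon$ be the support function of $e^{\varepsilon A}(\bar K+\varepsilon b)$. Its derivative at $\varepsilon=0$ is $w=\langle Ax(z)+b,z\rangle$. By \eqref{e: action},
$$\cF(u_\varepsilon)=e^{\varepsilon\tr A}V(\bar K)+\frac1q\int_{\Sn}e^{-\varepsilon\tr A}\,|e^{-\varepsilon A}z|^m(\bar u+\varepsilon\langle b,z\rangle)^{-q}dz.$$
At $\varepsilon=0$, the logarithm of the integrand has second derivative
$$B(z)=2m\big(|Az|^2-\langle Az,z\rangle^2\big)+q\,\frac{\langle b,z\rangle^2}{\bar u^2}\geq0.$$
Since $\bar u$ is a critical point of $\cF$,
$$\frac1\alpha\int wLw\,\frac{S_n(\bar u)}{\bar u}\,dz=\frac{d^2}{d\varepsilon^2}\Big|_{\varepsilon=0}\cF(u_\varepsilon)\geq(\tr A)^2V(\bar K)+\frac1q\int B\,\bar u^{-q}dz.$$
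The right side is positive. Indeed, $B\equiv0$ forces $b=0$ and $A$ to be a multiple of the identity, and then $\tr A\neq0$. Thus $L$ is positive definite on a space of dimension $\frac{(n+1)(n+2)}2+n+1=N+n+2$.
\end{proof}

Fix a soliton $\bar u$, and use the inner product in which $L$ is self-adjoint. Write $w=w_++w_-$, where $w_+$ is the projection of $w$ onto the span of the eigenfunctions with positive eigenvalue. Put
$$Q(w)=\|w_+\|^2-\|w_-\|^2.$$
We have $L\bar u=(1+n\alpha)\bar u$ and $L\langle b,z\rangle=\langle b,z\rangle$. These functions account for $n+2$ positive eigenvalues. By Lemma \ref{l: index}, the positive spectral subspace contains an $N$-dimensional space $\cW$ orthogonal to them.

\begin{lemma}[Cone condition]\label{l: cone}
There is $\varepsilon=\varepsilon(\bar u)>0$ with the following properties.
\begin{enumerate}
\item[(i)] If $\|u-\bar u\|_{C^3}\leq\varepsilon$, then $(a,b,w)\mapsto Q(au+\langle b,z\rangle+w)$ is positive definite on $\R\times\R^{n+1}\times\cW$.
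\item[(ii)] If $u_1,u_2$ solve \eqref{e: resc} and remain within $\varepsilon$ of $\bar u$ in $C^3$ for all $\tau\geq0$, then $Q(u_1-u_2)\leq0$ at $\tau=0$.
\end{enumerate}
\end{lemma}
\begin{proof}
Assertion (i) holds for $u=\bar u$, and hence for $u$ nearby.

For (ii), the difference $w=u_1-u_2$ satisfies
$$\partial_\tau w=Lw+a^{ij}(\nb_i\nb_jw+w\bar g_{ij}),\qquad \|a\|_{C^1}\leq C\varepsilon,$$
where $C$ depends on $\bar u$. Let $\beta$ be the least positive eigenvalue of $L$. Pair the equation with $w_+-w_-$ and integrate the last term by parts. This gives
$$\frac12\frac d{d\tau}Q(w)\geq\beta\|w_+\|^2-\langle Lw_-,w_-\rangle-C\varepsilon\big(\|w_+\|_{H^1}^2+\|w_-\|_{H^1}^2\big).$$
The function $w_+$ lies in a fixed finite-dimensional space, so $\|w_+\|_{H^1}\leq C\|w_+\|$. Also $\langle Lw_-,w_-\rangle\leq0$, and by ellipticity
$$\|w_-\|_{H^1}^2\leq C\big(\|w_-\|^2-\langle Lw_-,w_-\rangle\big).$$
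For small $\varepsilon$ we obtain $\frac d{d\tau}Q(w)\geq\beta Q(w)$. Since $Q(w)$ is bounded, it cannot be positive at $\tau=0$.
\end{proof}

As $C^3(\Sn)$ is separable, countably many of the open $C^3$ balls with center a soliton $\bar u$ and radius $\varepsilon(\bar u)$ cover the set of solitons. Denote their centers by $\bar u_i$. For $j\in\mathbb N$, put
$$\cA_{ij}=\{K\in\cC:\|u_K(\cdot,\tau)-\bar u_i\|_{C^3}\leq\varepsilon(\bar u_i)\text{ for all }\tau\geq j\}.$$
These sets are closed in $\cC$, and they cover $\cA$ by Lemma \ref{l: conv}.

\begin{lemma}[Avoidance]\label{l: avoid}
Let $Y\subset\R^k$ be a closed ball with $k<N$. The smooth families $Y\to\cC$ that miss $\cA_{ij}$ are open and dense among all smooth families.
\end{lemma}
\begin{proof}
Openness holds because $Y$ is compact and $\cA_{ij}$ is closed. For density, let $Q$ and $\cW$ be associated with $\bar u_i$.

Call an $N$-dimensional space $\cV\subset C^\infty(\Sn)$ \emph{transversal} at $K$ if there is $t_1<T(K)$, with $\tau(t_1)>j$, such that
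\begin{equation}\label{e: trans}
(a,b,v)\mapsto Q\big(a\,u_K(\cdot,\tau(t_1))+\langle b,z\rangle+\mathcal L_{K,t_1}v\big)
\end{equation}
is positive definite on $\R\times\R^{n+1}\times\cV$. For fixed $\cV$, this condition is open in $K$. Every $K\in\cA_{ij}$ has a transversal space: by Lemma \ref{l: cone}(i), it suffices to approximate a basis of $\cW$ in $L^2$ by elements of the range of $\mathcal L_{K,t_1}$.

Let $y\mapsto s_y$ be a smooth family that meets $\cA_{ij}$. By compactness, there are spaces $\cV_1,\dots,\cV_d$, one of which is transversal at each member of the family lying in $\cA_{ij}$. Put $\cV=\cV_1+\dots+\cV_d$ and
$$\Sigma=\{(y,v)\in Y\times\cV:\ |v|\leq\delta,\ s_y+v\in\cA_{ij}\}.$$
For small $\delta$, one of the $\cV_a$ is still transversal at $s_y+v$ for every $(y,v)\in\Sigma$.

Fix a point $p_*\in\Sigma$. Let $K$ be the corresponding body, and let $\cV_a$ and $t_1$ be as in \eqref{e: trans}. We claim that the quotient map from $\R^k\times\cV$ to $\R^k\times(\cV/\cV_a)$ is bi-Lipschitz on a neighborhood of $p_*$ in $\Sigma$. If not, there are points $p_l\neq p_l'$ of $\Sigma$, tending to $p_*$, such that
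$$\frac{p_l-p'_l}{|p_l-p_l'|}\to(0,v),\qquad 0\neq v\in\cV_a.$$
At time $t_1$, write the support functions of the corresponding solutions as $\sigma_lu_l+\langle o_l,z\rangle$ and $\sigma'_lu'_l+\langle o'_l,z\rangle$, where $u_l,u_l'$ are the rescaled solutions. Smooth dependence on the initial data gives, in $L^2$,
$$\sigma_l(u_l-u_l')=(\sigma_l'-\sigma_l)u_l'+\langle o_l'-o_l,z\rangle+|p_l-p_l'|\big(\mathcal L_{K,t_1}v+o(1)\big).$$
Divide by $|\sigma_l'-\sigma_l|+|o_l'-o_l|+|p_l-p_l'|$ and pass to a subsequence. Since $u_l'\to u_K(\cdot,\tau(t_1))$, the positivity of \eqref{e: trans} shows that $Q(u_l-u'_l)>0$ for large $l$.

On the other hand, for large $l$ both $u_l$ and $u_l'$ are taken at rescaled times greater than $j$. The solutions of the autonomous equation \eqref{e: resc} starting from them therefore remain within $\varepsilon(\bar u_i)$ of $\bar u_i$. This contradicts Lemma \ref{l: cone}(ii) and proves the claim.

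Consequently, $\Sigma$ has Hausdorff dimension at most $k+\dim\cV-N<\dim\cV$, and its projection to $\cV$ has measure zero. For almost every small $v\in\cV$, the family $s_y+v$ misses $\cA_{ij}$.
\end{proof}

\noindent\textbf{Proof of the main theorem.} Part (a) follows from Theorem \ref{t: dich} and Lemma \ref{l: conv}.

For (b), Theorem \ref{t: dich} gives the openness assertions. The smooth families $Y\to\cC$ form an open subset of the Fr\'echet space $C^\infty(Y\times\Sn)$, and hence a Baire space. By Lemma \ref{l: avoid}, the families that miss every $\cA_{ij}$ are dense, and they take values in $\cD$. The case $k=0$ is the density of $\cD$.

For (c), identify the traceless symmetric matrices with $\R^N$. For a convex body $M$, let $\Gamma(M)$ be the covariance matrix of the uniform probability measure on $M$, and let $\Xi(M)\in\R^N$ be the traceless part of $\log\Gamma(M)$. The map $\Xi$ is continuous, and it is invariant under translations and dilations. If $\Xi(M)=0$, then $\rho(M)\leq C(n)$ by John's lemma. By \eqref{e: J}, there is thus $J_1$ such that $\Xi(M)\neq0$ whenever $J(M)>J_1$.

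Fix $K\in\cC$, let $Y=\{A\in\R^N:|A|\leq R\}$, and consider the family $K^A=e^AK$. For large $R$, \eqref{e: J} gives $J(K^A)>J_1$ on $\partial Y$. We have $\Gamma(K^A)=e^A\Gamma(K)e^A$. Join $\Gamma(K)$ to the identity by a segment $\Gamma_\theta$ of positive definite matrices. For large $R$, the matrix $e^A\Gamma_\theta e^A$ is never a multiple of the identity when $A\in\partial Y$. Therefore $A\mapsto\Xi(K^A)$ is homotopic to $A\mapsto2A$ as a map $\partial Y\to\R^N\setminus\{0\}$, and it has degree one.

Suppose that $K^A\in\cD$ for every $A\in Y$. Let $M(A,\tau)$ be the body with support function $u_{K^A}(\cdot,\tau)$. For each $A$, the quantity $J(M(A,\tau))$ increases to infinity. By compactness there is $\tau_1$ with $J(M(A,\tau_1))>J_1$ for all $A\in Y$. The homotopy $\Xi(M(A,\tau))$, $0\leq\tau\leq\tau_1$, has no zero on $\partial Y$, by the monotonicity of $J$. At $\tau=\tau_1$ it has no zero in $Y$. This contradicts the degree being one, so $e^AK\in\cA$ for some $A$.

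The last paragraph used only the degree and the inequality $J>J_1$ on $\partial Y$. Both persist under small perturbations of the family. Hence every family close to $A\mapsto e^AK$ meets $\cA$, and density fails for $k=N$. \qed

\end{document}
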